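\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem*{DML}{Dynamical Mordell--Lang Conjecture (DML Conjecture)}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*)}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\title{\textbf{On the DML(1) property for endomorphisms of affine varieties: unramified orbits}}
\author{Claude}
\date{Autonomous unpublished manuscript}

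\begin{document}
\maketitle

\begin{abstract}
Let $f$ be an arbitrary endomorphism of an affine variety over $\Qb$, for instance a polynomial self-map of $\A^N$. Consider an orbit whose heights grow geometrically and which contains only finitely many ramification points of $f$. We prove that every irreducible curve meeting this orbit in an infinite set is $f$-periodic, as the dynamical Mordell--Lang conjecture predicts. Nothing is assumed about the dimension, the finiteness of $f$, its behavior at infinity, or the reductions of the orbit modulo primes.
\end{abstract}

\section{Introduction}

Varieties in this article are defined over $\Qb$, and $\mathbb{N}$ contains $0$. We write $\mathcal{O}_f(x)$ for the forward orbit of a point $x$ under an endomorphism $f$, and $h$ for the absolute logarithmic Weil height on $\A^N\subseteq\mathbb{P}^N$.

The following conjecture is due to Ghioca and Tucker \cite{GT09}.

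\begin{DML}
Let $X$ be a quasi-projective variety in characteristic zero with an endomorphism $f$. If an irreducible closed subvariety $V\subseteq X$ of positive dimension meets some orbit in a Zariski dense subset of $V$, then $V$ is \emph{periodic}: $f^n(V)\subseteq V$ for some $n\geq1$.
\end{DML}

Among the known cases are the following.
\begin{enumerate}
\item \'Etale endomorphisms, by the $p$-adic method \cite{Bel06,BGT10}.
\item Endomorphisms of $\A^2$ \cite{Xie17,Xie26}.
\item Products of endomorphisms of curves, in the recent preprint \cite{Zha}; see also \cite{XYZ}.
\end{enumerate}
Surveys can be found in \cite{BGT16,Xie26}. We are concerned with curves, and use the terminology of \cite{Xie26}.

\begin{definition}
The pair $(X,f)$ has the \emph{DML(1) property} if every irreducible curve in $X$ which meets an orbit in an infinite set is periodic.
\end{definition}

For polynomial self-maps of $\A^N$ with $N\geq3$ this property is open. Yang and Zheng have studied it for \emph{regular} endomorphisms, namely those which extend to $\mathbb{P}^N$. By Siegel's theorem the curve in question has normalization $\A^1$ or $\Gm$. They settled the $\Gm$-case in \cite{YZb}, and the $\A^1$-case in \cite{YZa,YZc} under bounds on the multiplicities of the periodic points at infinity. Their arguments depend on the extension to $\mathbb{P}^N$.

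Here we treat both cases for arbitrary maps. Our hypotheses concern only the orbit.

\begin{definition}\label{hyp}
Let $X\subseteq\A^N$ be a closed subvariety, possibly singular or reducible. Let $f$ be an endomorphism of $X$ and let $x\in X(\Qb)$ have an infinite orbit.
\begin{enumerate}
\item The orbit has \emph{geometric height growth} if $\sum_{j\leq n}h(f^j(x))=O(h(f^n(x)))$ as $n\to\infty$.
\item The orbit is \emph{eventually unramified} if $df$ is injective on the Zariski tangent space of $X$ at $f^n(x)$ for all large $n$.
\end{enumerate}
\end{definition}

Our main result is the following.

\begin{theorem}\label{mainthm}
Let $f$ be an endomorphism of an affine variety $X$ and let $x\in X(\Qb)$. Suppose that $\mathcal{O}_f(x)$ has geometric height growth and is eventually unramified. Then every irreducible closed curve $C\subseteq X$ with $\mathcal{O}_f(x)\cap C$ infinite is $f$-periodic.
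\end{theorem}

The $p$-adic method requires a prime modulo which the orbit eventually avoids the ramification locus. The heuristics of \cite{BGH13} suggest that one cannot count on such a prime in high dimension. Theorem \ref{mainthm} only requires avoidance in characteristic zero.

\begin{remark}
\begin{enumerate}
\item The growth condition holds whenever $h(f^n(x))\asymp n^l\alpha^n$ with $\alpha>1$. Compare the conjectures of Silverman \cite{Sil14}.
\item One may take $X$ to be the Zariski closure of a sufficiently late tail of the orbit. The ramification locus is then nowhere dense, and Definition \ref{hyp}(ii) is what the DML conjecture predicts for it. So for orbits of geometric height growth, the conjecture for this one closed subset implies the conjecture for all curves.
\item We do not prove the DML(1) property in full. Orbits without geometric height growth, and orbits which meet the ramification locus infinitely often, are not covered. In particular, Theorem \ref{mainthm} does not contain the results of \cite{Xie17,YZb,YZc}, which apply to all orbits of the maps they treat.
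\end{enumerate}
\end{remark}

We record some situations in which the hypotheses can be checked. Here $\lambda_i(f)$ is the $i$-th dynamical degree.

\begin{corollary}\label{cor}
Let $f$ be a dominant endomorphism of $\A^N$ and let $x\in\A^N(\Qb)$. The conclusion of Theorem \ref{mainthm} holds in each of the following cases.
\begin{enumerate}
\item The map $f$ has degree $d\geq2$, the canonical height $\lim d^{-n}h(f^n(x))$ is positive, and $\det Df$ has only finitely many zeros on $\mathcal{O}_f(x)$.
\item We have $\lambda_N(f)>\lambda_{N-1}(f)$, the orbit is Zariski dense, and $\det Df$ has only finitely many zeros on it.
\item We have $f(z)=(z_2,\dots,z_N,Q(z))$, where $Q$ is a nonlinear polynomial with coefficients in $\mathbb{N}$ which involves $z_1$, and the coordinates of $x$ are integers greater than $1$.
\end{enumerate}
\end{corollary}

In (i), the height condition holds for every infinite orbit of a regular endomorphism. In (ii), the condition on $\det Df$ is automatic for postcritically finite maps. Part (iii) is an unconditional statement about nonlinear recurrence sequences of any order.

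Theorem \ref{mainthm} reduces easily to the case $X=\A^N$. We call $(f,x,C)$ a \emph{counterexample} if $f$ is an endomorphism of $\A^N$, the orbit of $x$ has geometric height growth and contains no zero of $\det Df$, and $C$ is a non-periodic irreducible curve meeting the orbit in an infinite set. A \emph{restriction} replaces $(f,x)$ by $(f^r,f^j(x))$ in such a way that the intersection with $C$ stays infinite. It yields another counterexample. The theorem follows from two propositions.

\begin{proposition}\label{propA}
After a restriction, every counterexample admits an irreducible closed surface $Y\subseteq\A^N$ which contains the orbit and on which $f$ induces a dominant endomorphism.
\end{proposition}

\begin{proposition}\label{propB}
No counterexample admits such a surface.
\end{proposition}

The starting point is that two points of the orbit on $C$ are congruent modulo a single number $q$ of large height. Modulo $q$, the orbit becomes periodic. The product of the Jacobians along the period may be divisible by every prime factor of $q$, a Wieferich-type possibility which we cannot exclude directly. But at most of these primes it is much less divisible than $q$, and this suffices for a normal form. The normal form shows that $C$ and its preimages lie on formal surfaces along the orbit. Congruences modulo $q$ then force these surfaces to be algebraic.

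For Proposition \ref{propB} we use a backward chain of curves, as in \cite[Section 8]{Xie17} and \cite{YZb}. The same primes show that distant members of the chain share whole fibers. This bounds the monodromy of the chain, and leaves too little ramification for the $p$-adic contraction present in a counterexample.

We make the preparations in Section \ref{Sec2} and prove the main results in Section \ref{Sec3}.

\section{Preparations}\label{Sec2}

Throughout this section $(f,x,C)$ is a counterexample. Subsection \ref{sec2.1} fixes the notation. In subsection \ref{sec2.2} we find the primes, and in subsection \ref{sec2.3} we study the dynamics at them. The formal surfaces are constructed in subsection \ref{sec2.4}. Subsection \ref{sec2.5} contains a lemma on polynomials in one variable.

\subsection{Heights along the orbit}\label{sec2.1}

Put $d=\deg f$, $J=\det Df$, $x_j=f^j(x)$, $h_j=1+h(x_j)$ and $S=\{m\in\mathbb{N}\mid x_m\in C\}$. The letter $c$ denotes positive constants which may change from line to line. The sums $\bar h_j=h_0+\dots+h_j$ satisfy $\bar h_j\leq ch_j$. Hence $\bar h_{j-1}\leq\theta\bar h_j$ for some $\theta\in(0,1)$, and
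\begin{equation}\label{growth}
\bar h_{j-n}\leq c\,\theta^nh_j\qquad(0\leq n\leq j).
\end{equation}

We use Siegel's theorem in the following form: an irreducible affine curve with infinitely many points over a ring of $T$-integers has normalization $\A^1$ or $\Gm$ over $\Qb$; see \cite[Section 7.3]{BG06}. So $C$ has a normalization $P\colon\widetilde C\to\A^N$ with $\widetilde C=\A^1$ or $\Gm$. Let $t$ be the coordinate on $\widetilde C$, and write $t=\Psi^*/\Psi_*$ on $C$ with polynomials $\Psi^*,\Psi_*$. After a restriction, $\Psi_*(x_m)\neq0$ for every $m\in S$. Then $C$ is smooth at $x_m$, and $x_m=P(t_m)$ for a unique $t_m$. We have $h_m=\deg(C)h(t_m)+O(1)$.

Fix finitely many equations defining $C$. Choose a number field $K$ and a finite set $T$ of places, containing the archimedean ones, with ring of $T$-integers $R$. We require that $f$, $x$, $P$, $\Psi^*$, $\Psi_*$ and the equations are defined over $R$, and that $t_m\in\widetilde C(R)$ for all $m\in S$. This is possible because $P$ is finite.

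The absolute values $|\cdot|_v$ extend the standard ones on $\mathbb{Q}$. We put $n_v=[K_v:\mathbb{Q}_v]/[K:\mathbb{Q}]$ and write $\|\cdot\|_v$ for the maximum norm. The symbol $c_v$ denotes constants $\geq1$ which equal $1$ for almost all $v$. Balls and discs are taken over $\overline{K_v}$.

\begin{lemma}\label{jets}
There is a constant $c$ with the following property. Let $\varphi$ be a formal map over $K$ with $\varphi(0)=x_0$, let $\Phi$ be a polynomial over $K$ of degree at most $\Delta$, and let $k\geq0$. The Taylor coefficients $\alpha$ of degree at most $k$ of $\Phi\circ f^j\circ\varphi$ have a common denominator independent of $j$, and satisfy
\[
\log|\alpha|_v\leq c(\Delta+k)h_j+O(1)\qquad(v\in T).
\]
The term $O(1)$ does not depend on $j$.
\end{lemma}

\begin{proof}
We may truncate $\varphi$ in degree $k$. The first assertion holds because $f$ and $x$ are integral. Let $v\in T$. On the unit ball about $x_i$, the map $f$ is $\mathrm{e}^{ch_i}$-Lipschitz. So $f^j\circ\varphi$ maps a polydisc of radius $\exp(-c\bar h_j-O(1))$ into the unit ball about $x_j$. On that ball $\log|\Phi|_v\leq c\Delta h_j+O(1)$. Now apply Cauchy's inequality and \eqref{growth}.
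\end{proof}

\subsection{Good places}\label{sec2.2}

For $j\in S$ put $\Psi_j=\Psi_*$. For $j\notin S$ let $\Psi_j$ be one of the fixed equations of $C$ which does not vanish at $x_j$. For $m'\in S$ put
\[
b_{m'}=\prod_{j\leq m'}J(x_j)\Psi_j(x_j)\in R\setminus\{0\}.
\]
By \eqref{growth} there is $\kappa_0$ with $h(b_{m'})\leq\kappa_0h(t_{m'})$ for all large $m'\in S$.

\begin{definition}\label{good}
Let $m<m'$ be in $S$ and let $L\geq4N+2$ be an integer. Put $q=t_{m'}-t_m$ and $r=m'-m$. For $v\notin T$ put $\rho=|q|_v^{1/L}$. The place $v$ is \emph{$L$-good for $(m,m')$} if $\rho<1$ and $|b_{m'}|_v\geq\rho$. It is \emph{good} if it is $L$-good for some such $L$. The \emph{weight} of a set $V$ of places outside $T$ is $\sum_{v\in V}n_v\log|q|_v^{-1}$.
\end{definition}

Choose an infinite subset $S'\subseteq S$ such that for each $v\in T$ the sequence $(t_m)_{m\in S'}$ converges in $\mathbb{P}^1(K_v)$ to a point which is not one of its terms. We choose $S'$ anew whenever the data are changed.

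\begin{lemma}\label{weight}
Fix $L$, $\kappa\geq0$ and distinct $m_1,\dots,m_\nu\in S'$. For large $m'\in S'$, let $b'\in R\setminus\{0\}$ satisfy $h(b')\leq\kappa h(t_{m'})$. Then there are pairwise disjoint sets $V_1,\dots,V_\nu$, where $V_l$ consists of $L$-good places for $(m_l,m')$ at which $|b'|_v\geq\rho$, whose weights add up to at least
\[
(\nu-L(\kappa_0+\kappa))h(t_{m'})-O(1).
\]
In particular, given $L$ and $\varepsilon>0$, infinitely many $m\in S'$ have the following property: for infinitely many $m'\in S'$, the $L$-good places for $(m,m')$ have weight at least $(1-\varepsilon)h(t_{m'})$.
\end{lemma}

\begin{proof}
Put $q_l=t_{m'}-t_{m_l}$. It stays away from $0$ at the places in $T$, so $\sum_{v\notin T}n_v\log|q_l|_v^{-1}=h(t_{m'})+O(1)$. Assign each $v\notin T$ to one index $l$ which minimizes $|q_l|_v$. If $v$ is not assigned to $l$, then $|q_l|_v\geq\min_{l'\neq l}|t_{m_l}-t_{m_{l'}}|_v$. So the places assigned to $l$ have weight $h(t_{m'})+O(1)$.

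Discard those with $|q_l|_v=1$ or $|b_{m'}b'|_v<|q_l|_v^{1/L}$. The discarded weight, summed over $l$, is at most $Lh(b_{m'}b')$. This proves the first assertion. For the second, take $b'=1$ and $\nu>2L\kappa_0/\varepsilon$. Then any $\nu$ elements of $S'$ contain one with the stated property.
\end{proof}

For each pair $m<m'$ in $S$, choose $m^\flat\in(m,m']$ whose class modulo $r$ contains infinitely many elements of $S$. Put $r^\flat=m^\flat-m$.

\begin{lemma}\label{cycle}
Let $v$ be good for $(m,m')$.
\begin{enumerate}
\item If $j,j'\geq m$ and $j\equiv j'\pmod r$, then $\|x_j-x_{j'}\|_v\leq|q|_v$.
\item If $j\geq m$ and $n\leq r$, then $|\det Df^n(x_j)|_v\geq\rho$.
\item We have $m^\flat\in S$. Every $m''\in S$ with $m''\geq m$ and $m''\equiv m^\flat\pmod r$ satisfies $|\Psi_*(x_{m''})|_v\geq\rho$ and $|t_{m''}-t_{m^\flat}|_v\leq|q|_v/\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
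We have $x_m\equiv x_{m'}$ modulo $q$, which gives (i). Every factor of $b_{m'}$ has absolute value at least $\rho>|q|_v$. Hence $|J(x_j)|_v$ is $r$-periodic for $j\geq m$, which gives (ii). For the same reason $|\Psi_{m^\flat}(x_{m''})|_v\geq\rho$. So $\Psi_{m^\flat}$ is not an equation of $C$, that is, $m^\flat\in S$. The last inequality follows from $t=\Psi^*/\Psi_*$.
\end{proof}

\subsection{Dynamics at a good place}\label{sec2.3}

In this subsection $v$ is good for $(m,m')$ and has residue characteristic $p$. We drop it from the notation. Put $F=f^r$, and let $a=x_j$ for some $j\geq m$. The next lemma is a Poincar\'e--Dulac normal form which only takes the absolute values of the eigenvalues into account, so that no small divisors occur.

\begin{lemma}\label{normal}
Over a finite extension of $K_v$ there are an affinoid neighborhood $\Omega$ of $a$ with $F(\Omega)\subseteq\Omega$, an analytic isomorphism $w=(w_1,\dots,w_N)$ from $\Omega$ to the closed unit polydisc, integers $\sigma_i\geq0$, and an element $\varpi$ with $0<|\varpi|<1$, such that the following hold.
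\begin{enumerate}
\item The set $\Omega$ contains the closed ball of radius $\rho^{4N}$ about each of its points. The map $w$ is $\rho^{-4N}$-Lipschitz and $w^{-1}$ is $1$-Lipschitz.
\item Put $\Lambda_s(w)=(s^{\sigma_i}w_i)_i$. Then $F=\Lambda_\varpi\circ U$, where $U$ is an automorphism of the polydisc which commutes with every $\Lambda_s$ and whose reduction is linear and diagonal.
\item We have $|\varpi^{\sigma_i}|\geq\rho$, and $|\sigma_i|\geq\rho^{N![K:\mathbb{Q}]}$ if $\sigma_i\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translate $a$ to $0$, and make $DF(a)$ upper triangular by a unimodular change of basis. Its eigenvalues $\alpha_i$ satisfy $\rho\leq|\alpha_i|\leq1$. Let $A=\mathrm{diag}(\alpha_i)$. Take $\pi$ with $|\pi|=\rho$ and divide the $i$-th coordinate by $\pi^{2N+2i}$. Let $\Omega$ be the unit polydisc in these coordinates. Since $\|F(a)-a\|\leq\rho^{4N+2}$, we get $F\equiv A$ modulo $\pi^2$. So $F=A\circ(\mathrm{id}+E)$ with Gauss norm $\|E\|\leq\rho$.

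Call the monomial $w^I$ in the $i$-th component \emph{resonant} if $|\alpha^I|=|\alpha_i|$. Let $\eta$ be the norm of the nonresonant part $E'$ of $E$. Define $\phi$ by dividing each coefficient of $E'$ by $1-\alpha^I/\alpha_i$, whose absolute value is $\max\{1,|\alpha^I/\alpha_i|\}$. Both $\phi$ and $\phi^A=A^{-1}\circ\phi\circ A$ have norm at most $\eta$, and $\phi-\phi^A=E'$. Therefore
\begin{align*}
(\mathrm{id}+\phi)\circ F\circ(\mathrm{id}+\phi)^{-1}&=A\circ(\mathrm{id}+\phi^A)\circ(\mathrm{id}+E)\circ(\mathrm{id}+\phi)^{-1}\\
&=A\circ(\mathrm{id}+E-E'+E'')
\end{align*}
with $\|E''\|\leq\rho\eta$. Repeat this step. The changes of coordinates are isometries and converge, and in the limit only resonant monomials remain.

Put $\sigma_i=N!\,\mathrm{ord}_v(\alpha_i)\in\mathbb{N}$ and take $\mathrm{ord}_v(\varpi)=1/N!$. Then (i) and (ii) hold. If $\sigma_i\neq0$, then $|\sigma_i|\geq2^{-\sigma_i}\geq|\alpha_i|^{N![K:\mathbb{Q}]}$, which gives (iii).
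\end{proof}

Let $w_+$ be the tuple of those $w_i$ with $\sigma_i>0$, and let $W=\{w_+=0\}$. Then $\bigcap_kF^k(\Omega)=W$. Moreover
\begin{equation}\label{wplus}
w_+\circ F=M\cdot w_+,\qquad\|M\|\leq1,\quad\|M^{-1}\|\leq\rho^{-1},
\end{equation}
for a matrix $M$ of analytic functions. The vector field
\[
\cX=\sum_i\sigma_iw_i\,\partial/\partial w_i
\]
is $F$-invariant, and its zero set is $W$.

Some iterate $U^\ell$ is congruent to the identity modulo $p^2$. By \cite[Theorem 1]{Poo14} there is an analytic flow $\Theta(w,k)$, defined for $\|w\|\leq1$ and $|k|\leq1$, with $\Theta(w,k)=U^{\ell k}(w)$ for $k\in\mathbb{N}$. Let $\cY$ be its infinitesimal generator. It is invariant under $U$ and every $\Lambda_s$, so it is $F$-invariant and commutes with $\cX$. The points $a_k=F^k(a)$ satisfy
\begin{equation}\label{orbit}
a_{k_0+\ell k}=\Lambda_{\varpi^{k_0+\ell k}}\,\Theta(U^{k_0}(a),k).
\end{equation}
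At a point where $\cX$ and $\cY$ are independent, they are tangent to a unique smooth formal surface, which we call the \emph{leaf} at this point.

\begin{lemma}\label{leaf}
Let $\gamma$ be an analytic map from a closed disc to $\Omega$ whose image lies in a non-periodic irreducible curve $C'$. Suppose that $a_k=\gamma(s_k)$ for $k$ in an infinite set. Then $\cX$ and $\cY$ are independent at every $a_k$ with $k\geq0$. For all but finitely many $k$ in the set, the germ of $C'$ at $a_k$ is smooth, lies in the leaf, and is tangent to $\mu_k\cX+\cY$ at $a_k$ for some scalar $\mu_k$. Each value of $\mu_k$ occurs only finitely often.
\end{lemma}

\begin{proof}
Choose a class $k_0$ modulo $\ell$ which contains infinitely many of these $k$. In the closed polydisc with coordinates $(t,s,k)$, consider the analytic subset
\[
\gamma(t)=\Lambda_s\Theta(U^{k_0}(a),k).
\]
It has finitely many irreducible components. By \eqref{orbit} it contains infinitely many points with $s\neq0$ and distinct values of $t$. So on some component $t$ is nonconstant and $s$ is not identically zero. Differentiating the equation at general points of this component, we find that $\gamma'(t)$ lies in the span of $\cX$ and $\cY$ for infinitely many $t$. Hence $\gamma'=A\cX+B\cY$ along $\gamma$, with $A,B$ meromorphic on the disc.

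Suppose that $\gamma'$ is a meromorphic multiple of a constant linear combination of $\cX$ and $\cY$. For two large indices $k<k'$, the germs of $C'$ at $a_k$ and $a_{k'}$ are then integral curves of one $F$-invariant vector field, which is nonzero at these points. So $F^{k'-k}$ maps the first germ to the second, and $C'$ is periodic. This is excluded.

Therefore $\cX\wedge\cY$ is not identically zero along $\gamma$, and $A/B$ is nonconstant. A nonzero meromorphic function on a closed disc has finitely many zeros and poles. So $\cX\wedge\cY$ is nonzero at some $a_k$, and by invariance at all of them. The remaining assertions hold with $\mu_k=(A/B)(s_k)$.
\end{proof}

\subsection{The backward chain and the formal surfaces}\label{sec2.4}

\begin{proposition}\label{setup}
After a restriction, the following hold.
\begin{enumerate}
\item There are pairwise distinct irreducible curves $C_{-n}$ over $K$, with $C_0=C$ and $f(C_{-n})\subseteq C_{-n+1}$. For \emph{all} $m\in S$ and $n\leq m$, the curve $C_{-n}$ is the only component of $f^{-n}(C)$ through $x_{m-n}$, and it is smooth there.
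\item The germs at $x_0$ of the curves $C_{-m}$, $m\in S$, lie in a smooth formal surface $\Sigma_0$ defined over $K$. Only finitely many of them have any given tangent line. We put $\Sigma_j=f^j(\Sigma_0)$.
\item For some finite place $v_0$ there are a closed disc $\mathbb{B}_0$ containing every $t_m$ and an analytic vector field $\cX_0$ near $P(\mathbb{B}_0)$. For every $m\in S$, this field is tangent to $\Sigma_m$ and is not tangent to $C$ at $x_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{weight}, some pair has a good place $v_0$. Apply Lemma \ref{normal} with $a=x_{m^\flat}$. Call $k$ a return if $a_k\in C$, and then write $a_k=P(s_k)$. Choose a sequence of returns which is constant modulo $\ell$, converges in $\mathbb{Z}_p$, and along which $s_k$ tends to some $\tau$. Then $P(\tau)\in W$, and $\Psi_*(P(\tau))\neq0$ by Lemma \ref{cycle}.

Let $\mathbb{B}_0$ be a closed disc about $\tau$ with $P(\mathbb{B}_0)\subseteq\Omega$, on which no nonzero component of $w_+\circ P$ vanishes outside $\tau$. Lemma \ref{leaf} applies to $P|_{\mathbb{B}_0}$. In particular $w_+(a_k)\neq0$ for all $k$. By \eqref{orbit} and $t=\Psi^*/\Psi_*$, there is an arithmetic progression containing infinitely many returns, all of which have $s_k\in\mathbb{B}_0$. We restrict to this progression, starting after the exceptions in Lemma \ref{leaf}. Since $w_+(a_k)\to0$, we now have $s_k\to\tau$ along all returns.

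Let $k$ be a return and let $n\leq k$. On the disc $|t-\tau|\leq|s_k-\tau|$ we have $|w_i(P(t))|\leq|w_i(a_k)|\leq|\varpi|^{k\sigma_i}$ whenever $\sigma_i>0$. So $U^{-n}\circ\Lambda_\varpi^{-n}\circ P$ maps this disc into $\Omega\cap F^{-n}(C)$. The image lies in one irreducible component of $F^{-n}(C)$. It contains $a_{k-n}$, and it contains $a_{k'-n}$ for all large returns $k'$. At each of these points $F^{-n}(C)$ is a smooth curve, because $F^n$ is \'etale there. Hence the component does not depend on $k$. The resulting curves have infinitely many $K$-points, and they are distinct because $C$ is not periodic. This proves (i).

Let $\Sigma_0$ be the leaf at the new starting point and let $\cX_0=\cX$. Lemma \ref{leaf} gives (ii) and (iii), apart from the field of definition. The tangent plane of $\Sigma_0$ is spanned by $K$-rational lines. Write $\Sigma_0$ as a graph over this plane. The homogeneous part of degree $k$ of the graph is determined, through linear equations, by the parts of lower degree and by $k+1$ of the germs with distinct tangents. By induction it is defined over $K$.
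\end{proof}

These properties persist when an initial segment of the orbit is removed.

\begin{lemma}\label{tangent}
Assume the conclusion of Proposition \ref{setup}. Let $v$ be good for any pair $(m,m')$, and apply Lemma \ref{normal} with $a=x_m$. Then $\cX(x_m)\neq0$, and $\cX$ is tangent to $\Sigma_m$ and $\Sigma_{m'}$.
\end{lemma}

\begin{proof}
The curve $C'=C_{-r^\flat}$ is not periodic and contains infinitely many $a_k$. These lie in a compact subset of $K_v^N$, so infinitely many lie on one small disc of the normalization of $C'$. By Lemma \ref{leaf}, the leaf at $x_m$ contains the germs of $F^{-k}(C')$ for infinitely many such $k$, with infinitely many tangent lines. These germs also lie in $\Sigma_m$. As in the last proof, they determine the surface. So $\Sigma_m$ is the leaf at $x_m$, and $\Sigma_{m'}=F(\Sigma_m)$ is the leaf at $x_{m'}$.
\end{proof}

\subsection{A lemma on polynomials}\label{sec2.5}

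Estimates of the following kind appear in the work of Ingram \cite{Ing12}.

\begin{lemma}\label{diam}
There are constants $c_v$, depending only on $d^N$, with the following property. Let $G\in\overline{K_v}[t]$ be a composition of monic polynomials of degrees between $1$ and $d^N$. Let $B\subseteq\overline{K_v}$ be a nonempty set containing the critical values of $G$. Then
\[
\mathrm{diam}\,G^{-1}(B)\leq c_v(\mathrm{diam}\,B)^{1/\deg G}.
\]
\end{lemma}

\begin{proof}
First let $G$ have degree $e$ with $2\leq e\leq d^N$. After translations, $0\in B$ and $G=t^e+\alpha_2t^{e-2}+\dots+\alpha_e$. Give $\alpha_i$ the weight $i$. The elementary symmetric functions of the critical values are weighted homogeneous polynomials in the $\alpha_i$ over $\mathbb{Q}$. If they all vanish, then $G'$ divides $G$, so $G=t^e$. The Nullstellensatz now gives $|\alpha_i|_v^{1/i}\leq c_v(\mathrm{diam}\,B)^{1/e}$. This bounds the roots of $G-\beta$ for $\beta\in B$.

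In general, apply this case to each nonlinear factor in turn. The constants multiply to at most $c_v^{1+1/2+1/4+\cdots}=c_v^2$.
\end{proof}

\section{Proof of the main results}\label{Sec3}

Proposition \ref{propA} is proved in subsection \ref{sec3.1} and Proposition \ref{propB} in subsection \ref{sec3.2}. We deduce Theorem \ref{mainthm} and Corollary \ref{cor} in subsection \ref{sec3.3}.

\subsection{Proof of Proposition \ref{propA}}\label{sec3.1}

We assume the conclusion of Proposition \ref{setup}.

\begin{lemma}\label{small}
Fix $m\in S$. As $m'\to\infty$ in $S$, the tangent line of $C_{-(m'-m)}$ at $x_m$ has height $o(h_{m'})$.
\end{lemma}

\begin{proof}
Fix $n$. By Siegel's theorem $C_{-n}$ is parametrized by Laurent polynomials, so its map of tangent directions has degree at most $\deg C_{-n}$. Its tangent line at $x_{m'-n}$ therefore has height at most $h_{m'-n}+O_n(1)$. Pull this line back by $Df^{m'-n}(x_0)$ and push it forward by $Df^m(x_0)$. By Lemma \ref{jets} and \eqref{growth}, the result has height at most $c\theta^nh_{m'}+O_n(1)$, with $c$ independent of $n$.
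\end{proof}

Choose a coordinate function $u$ which is nonconstant on $C$. Choose polynomials $y,y_3,\dots,y_N$ over $R$ which vanish on $C$ and such that $(u,y,y_3,\dots,y_N)$ is \'etale at the generic point of $C$. We may order them so that $\cX_0y$ is not identically zero on $P(\mathbb{B}_0)$. Remove an initial segment of the orbit. Then for every $m\in S$ these functions are local coordinates at $x_m$, and $(u,y)$ are coordinates on $\Sigma_m$. So $\Sigma_m$ has equations
\[
y_i=\sum_{k\geq1}\vartheta^{(m)}_{i,k}\,y^k\quad(3\leq i\leq N),\qquad\vartheta^{(m)}_{i,k}\in K[[u-u(x_m)]]=K[[t-t_m]].
\]

The next proposition is in the spirit of the theorem of Hall and Ruzsa \cite{Hal71,Ruz71}, according to which a slowly growing sequence that preserves congruences is polynomial.

\begin{proposition}\label{rational}
For all $i,k$ there is a rational function in $K(t)$ whose expansion at $t_m$ is $\vartheta^{(m)}_{i,k}$ for every $m\in S$.
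\end{proposition}

\begin{proof}
Fix $i,k$ and write $\vartheta^{(m)}=\vartheta^{(m)}_{i,k}$.

\emph{Step 1: two formulas for $\vartheta^{(m)}$.} Let $\mathcal{V}$ be an analytic vector field tangent to $\Sigma_m$. Apply $\mathcal{V}^k$ to the equation for $y_i$ and restrict to $C$. This expresses $k!(\mathcal{V}y)^k\vartheta^{(m)}$ through the earlier coefficients and their $u$-derivatives. By induction,
\begin{equation}\label{ND}
\mathcal{D}^e\vartheta^{(m)}=\mathcal{N},\qquad\mathcal{D}=(u\circ P)'\cdot(\mathcal{V}y)\circ P.
\end{equation}
Here $e\geq1$ depends only on $k$, and $\mathcal{N}$ is a universal polynomial over $\mathbb{Q}$ in the restrictions of $\mathcal{V}^ju$, $\mathcal{V}^jy$, $\mathcal{V}^jy_i$ $(0\leq j\leq k)$ to $C$ and their $t$-derivatives. Let $b_0$ be a common denominator of this polynomial.

Taking $\mathcal{V}=\cX_0$, we see that all the $\vartheta^{(m)}$ are expansions of one meromorphic function $\vartheta$ on $\mathbb{B}_0$. So it suffices to find a rational function which agrees with $\vartheta$ at infinitely many $t_m$.

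Next, let $\varphi$ be a formal parametrization of $\Sigma_0$ over $K$. Rescale its two variables so that its coefficients of degree at most $k+e$ lie in $R$. Put $\varphi_m=f^m\circ\varphi$, and let $\beta_m\in R\setminus\{0\}$ be the Jacobian of $(u,y)\circ\varphi_m$ at $0$. By the inverse function theorem, the Taylor coefficients of $\vartheta^{(m)}$ of degree at most $e$ are universal integer polynomials in $\beta_m^{-1}$, the coefficients of degree at most $k+e$ of $(u,y,y_i)\circ\varphi_m$, and the Taylor coefficients of $u\circ P$ at $t_m$. By Lemma \ref{jets} there is $\kappa$ such that
\[
h(\beta_m),\ h(\vartheta(t_m))\leq\kappa h(t_m)\qquad\text{for all large }m\in S.
\]

Fix $m\in S'$ and let $m'\in S'$ be large. Put $\xi=P'(t_m)$. By Lemma \ref{small}, the curve $C_{-r}$ has a nonzero tangent vector $\xi'\in R^N$ at $x_m$ whose coordinates have height $o(h_{m'})$. By Proposition \ref{setup}(ii), the vectors $\xi,\xi'$ span the tangent plane of $\Sigma_m$. Let $\omega_{m,m'}$ be a nonzero coordinate of $\xi\wedge\xi'$.

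In Steps 2 and 3, $v$ is an $L$-good place for $(m,m')$ with
\begin{equation}\label{extra}
|b_0\beta_m\beta_{m'}\omega_{m,m'}|_v\geq\rho.
\end{equation}
We use Lemma \ref{normal} with $a=x_m$, and \eqref{ND} with $\mathcal{V}=\cX$, as Lemma \ref{tangent} allows. We write $A\ll B$ if $A\leq\rho^{-c}B$ for some $c$ depending only on $N$, $K$ and $k$. We fix $L$ large in terms of these three. The map $P$ sends the disc $|t-t_m|\leq\rho^{4N}$ into $\Omega$. On this disc $\mathcal{N}$ and $\mathcal{D}$ are analytic and $\ll1$.

\emph{Step 2: we have $|\mathcal{D}(t^*)|\gg|q|$ for some $t^*\in\{t_m,t_{m'}\}$.} Put $\mu=\|w_+(x_m)\|$, which is positive by Lemma \ref{tangent}. Write $\cX(x_m)=\alpha\xi+\alpha'\xi'$. By Lemma \ref{normal}(i),(iii) and \eqref{extra},
\[
\mu\ll\max\{|\alpha|,|\alpha'|\}\ll\mu\qquad\text{and}\qquad\|dw_+(\cX(x_m))\|\gg\mu.
\]
The function $w_+\circ P$ has norm at most $\mu$ at both $t_m$ and $t_{m'}$. Put $\xi^+=P'(t_{m'})$ and $\mu'=\mu/|q|+|q|$. Taylor's formula gives $\|dw_+(\xi)\|\ll\mu'$ and $\|dw_+(\xi^+)\|\ll\mu'$.

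We have $\|\xi^+\|=\|\xi\|\geq\rho$, so $DF(x_m)\xi'=\lambda\xi^+$ with $|\lambda|\ll1$. Differentiating \eqref{wplus}, we get $\|dw_+(\xi')\|\ll\mu'$ as well. Thus $\mu\ll\|dw_+(\alpha\xi+\alpha'\xi')\|\ll\mu\mu'$, that is, $\mu'\gg1$. Since $|q|=\rho^L$ and $L$ is large, this means $\mu\gg|q|$.

By the invariance of $\cX$,
\[
\cX(x_m)\wedge\xi=\alpha'\,\xi'\wedge\xi,\qquad\cX(x_{m'})\wedge\lambda\xi^+=\alpha\,DF(x_m)\xi\wedge DF(x_m)\xi'.
\]
So $\|\cX\wedge P'\|\gg|q|$ at one of the two points. By \eqref{extra}, every bivector $\zeta$ tangent to $\Sigma_m$ at $x_m$, or to $\Sigma_{m'}$ at $x_{m'}$, satisfies $|(du\wedge dy)(\zeta)|\geq\rho\|\zeta\|$. As $(du\wedge dy)(P'\wedge\cX)=\mathcal{D}$, the claim follows.

\emph{Step 3: we have $|\vartheta(t_{m'})-\vartheta(t_m)|\ll|q|$.} Let $Q$ and $Q'$ be the Taylor polynomials of degree $e$ of $\vartheta^{(m)}$ and $\vartheta^{(m')}$. Their coefficients are $\ll1$ by Step 1 and \eqref{extra}. By \eqref{ND}, the functions $\mathcal{N}-\mathcal{D}^eQ$ and $\mathcal{N}-\mathcal{D}^eQ'$ vanish to order at least $e+1$ at $t_m$ and $t_{m'}$ respectively. So both are $\ll|q|^{e+1}$ at $t^*$. Step 2 gives $|Q(t^*)-Q'(t^*)|\ll|q|$, and the claim follows.

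\emph{Step 4: interpolation.} Take $2\nu$ distinct elements $m_l\in S'$. By linear algebra there are $A,B\in R[t]$ of degree at most $\nu$, not both zero, with $A(t_{m_l})\vartheta(t_{m_l})=B(t_{m_l})$ for all $l$. Necessarily $A\neq0$. For large $m'\in S'$ put $Z=A(t_{m'})\vartheta(t_{m'})-B(t_{m'})$. Then
\[
h(Z)\leq(\nu+\kappa)h(t_{m'})+O(1).
\]
Apply Lemma \ref{weight} to $b'=b_0\beta_{m'}\prod_l\beta_{m_l}\omega_{m_l,m'}$, which has height at most $(\kappa+1)h(t_{m'})$ for large $m'$. For $v\in V_l$, Step 3 gives $|Z|_v\leq|t_{m'}-t_{m_l}|_v^{3/4}$, since $L$ is large. If $Z\neq0$, it follows that
\[
h(Z)\geq\tfrac34\bigl(2\nu-L(\kappa_0+\kappa+1)\bigr)h(t_{m'})-O(1).
\]
The numbers $L,\kappa_0,\kappa$ do not depend on $\nu$. Taking $\nu$ large, we conclude that $Z=0$ for all large $m'\in S'$.
\end{proof}

As in the algebraicity criteria of \cite{Bos01,Xie24}, it remains to bound the order to which a polynomial can vanish on the formal surface.

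\begin{proof}[Proof of Proposition \ref{propA}]
Let $\Phi$ be a polynomial over $K$ of degree at most $\Delta$ which is not identically zero on $\Sigma_0$. Fix $n\in S'$. For $m\in S'$ with $m\geq n$, put $j=m-n$. The functions $(u,y)\circ f^n$ are coordinates on $\Sigma_j$, in which $C_{-n}$ is defined by $y\circ f^n=0$. The derivatives of $\Phi$ with respect to the \'etale coordinates $(u,y,y_3,\dots,y_N)\circ f^n$ are rational functions. So Proposition \ref{rational} gives
\[
\Phi|_{\Sigma_j}=\sum_{k\geq M}\psi_k\cdot(y\circ f^n)^k,\qquad\psi_M\neq0,
\]
where the $\psi_k\in K(C_{-n})$ do not depend on $j$ and are regular at each such $x_j$. Let $o$ be the order of $\psi_M$ at $x_0$. We claim that
\begin{equation}\label{order}
o\leq c_n\Delta+M/2,
\end{equation}
with $c_n$ independent of $\Phi$.

Write $K(C_{-n})=K(s)$ with $s(x_0)=0$. For $v\in T$, the values $s(x_j)$ stay away from $0$ as $m\to\infty$, because $t_m$ stays away from $t_n$. Hence
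\[
\sum_{v\notin T}n_v\log^+|s(x_j)|_v^{-1}=h_j/\deg C_{-n}+O(1).
\]
Let $\varphi$ parametrize $\Sigma_0$, with linear part over $R$. The part of degree $M$ of $\Phi\circ f^j\circ\varphi$ is $\psi_M(x_j)$ times the $M$-th power of the linear part of $y\circ f^m\circ\varphi$, which is nonzero and integral. For large $m$ let $\alpha$ be one of its nonzero coefficients. The denominator of $\alpha$ is bounded, and $\psi_M$ vanishes to order $o$ at $s=0$. Therefore
\[
|\alpha|_v\leq c_v\min\{1,|s(x_j)|_v\}^o\qquad(v\notin T).
\]
For $v\in T$, fix $i\geq0$ and apply Lemma \ref{jets} to $\Phi\circ f^i$ at the index $j-i$. It gives $\log|\alpha|_v\leq c(\Delta d^i+M)\theta^ih_j+O(1)$. Letting $m\to\infty$ in the product formula, we obtain $o\leq c\deg(C_{-n})\theta^i(\Delta d^i+M)$. Choosing $i$ large in terms of $n$ proves \eqref{order}.

Apply this to two elements $n_1\neq n_2$ of $S'$, with invariants $M_1,o_1$ and $M_2,o_2$. The curves $C_{-n_1}$ and $C_{-n_2}$ are distinct and pass through $x_0$. So $\Phi|_{\Sigma_0}$ is divisible by $(y\circ f^{n_1})^{M_1}(y\circ f^{n_2})^{M_2}$, which gives $o_1\geq M_2$ and $o_2\geq M_1$. By \eqref{order}, all four numbers are $O(\Delta)$. The multiplicity of $\Phi|_{\Sigma_0}$ at $x_0$ is at most $M_1+o_1=O(\Delta)$.

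Thus the restrictions to $\Sigma_0$ of the polynomials of degree at most $\Delta$ form a space of dimension $O(\Delta^2)$. Hence the Zariski closure $Y_0$ of $\Sigma_0$ is an irreducible surface. So is the Zariski closure $Y_j=\overline{f^j(Y_0)}$ of $\Sigma_j$. By Proposition \ref{rational}, the surface $Y=Y_m$ is the same for all $m\in S$. So the sequence $(Y_j)$ is eventually periodic, and all elements of $S$ are congruent modulo its exact period $r$. The restriction $(f^r,x_m)$, for any $m\in S$, has the required properties.
\end{proof}

\subsection{Proof of Proposition \ref{propB}}\label{sec3.2}

Suppose that a counterexample admits such a surface $Y$. After a restriction we may assume Proposition \ref{setup}(i), the only part of that proposition which we now need. Every $C_{-n}$ contains infinitely many points of the orbit, so it lies in $Y$ and has normalization $\A^1$ or $\Gm$.

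If some $C_{-n}$ has normalization $\Gm$, we replace $C$ by it and renew the choices of subsection \ref{sec2.1}. Proposition \ref{setup}(i) persists. So we may assume that the normalizations are all $\A^1$ or all $\Gm$. In the second case the punctures are $K$-rational, because they map bijectively to those of $\widetilde C$. Thus there are normalization maps $P_n$ over $K$, with $P_0=P$, and polynomials $g_n\in K[t]$ such that
\[
f\circ P_n=P_{n-1}\circ g_n.
\]
The $g_n$ are monomials in the $\Gm$-case. Since $J\circ P_n\neq0$, B\'ezout's theorem gives $\deg g_n\leq d^N$. Put
\[
G_n=g_1\circ\dots\circ g_n,\qquad D_n=\deg G_n,\qquad\delta_n=\deg C_{-n},\qquad a_n=\delta_n/D_n.
\]
Then $a_n=\lim_{m\in S}h_{m-n}/h(t_m)$. So \eqref{growth} gives
\begin{equation}\label{decay}
a_{n+k}\leq c\,\theta^ka_n.
\end{equation}
In particular $D_n\to\infty$.

For $m<m'$ in $S$ and $n\leq r$, consider the finite Galois-stable set
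\[
\cZ=\{z\in C_{-n}\cap C_{-n-r^\flat}\mid f^n(z)=x_m,\ \det Df^n(z)\neq0\}.
\]

\begin{lemma}\label{share}
If $v$ is $L$-good for $(m,m')$, then some point $z\in\cZ$, viewed over $\overline{K_v}$, satisfies $\|z-x_{m'-n}\|_v\leq|q|_v^{1-1/L}$.
\end{lemma}

\begin{proof}
Let $\iota$ be the inverse branch of $f^n$ which sends $x_{m'}$ to $x_{m'-n}$. Let $\iota^\flat$ be the inverse branch of $f^{r^\flat}$ which sends $x_{m^\flat}$ to $x_m$. By Lemma \ref{cycle}(ii) and Hensel's lemma, each is analytic and $\rho^{-1}$-Lipschitz on the open ball of radius $\rho^2$. Its value is the only preimage at distance less than $\rho$ from the image of the center. Put $z=\iota(x_m)$, so that $\|z-x_{m'-n}\|_v\leq|q|_v/\rho$.

On the disc $|t-t_{m'}|_v\leq|q|_v$, the map $\iota\circ P$ takes values in $f^{-n}(C)$ and passes through $x_{m'-n}$. So it takes values in $C_{-n}$. Evaluating at $t_m$ gives $z\in C_{-n}$.

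Since $L>4$, the map $\iota\circ\iota^\flat\circ P$ is defined on the disc $|t-t_{m^\flat}|_v\leq|q|_v/\rho$. By Lemma \ref{cycle} and the uniqueness above, it sends $t_{m''}$ to $x_{m''-r^\flat-n}\in C_{-n-r^\flat}$ for infinitely many $m''\in S$. So it takes values in $C_{-n-r^\flat}$. Evaluating at $t_{m^\flat}$ gives $z\in C_{-n-r^\flat}$.
\end{proof}

Let $H_k$ be the pull-back of the hyperplane class by $f^k|_Y$, on a smooth projective model of $Y$ which resolves the maps under consideration. Put $d_k=H_k\cdot H_0$. The limit $\lambda_1=\lim d_k^{1/k}$ exists \cite{DS05}. Let $\lambda_2$ be the topological degree of $f|_Y$. We use Siu's inequality \cite[Theorem 2.2.15]{Laz04}: if $A,B$ are nef classes on a projective variety of dimension $e$ and $A^e>eA^{e-1}\cdot B$, then $A-B$ is big.

\begin{lemma}\label{large}
We have $\lambda_2>\lambda_1$.
\end{lemma}

\begin{proof}
Suppose $\lambda_2\leq\lambda_1$. We first show that $\delta_n=\mathrm{e}^{o(n)}$, by a recursive inequality of the type introduced in \cite{XieR}. Put $\gamma_k=d_{2k}/(3d_k)=\lambda_1^{k+o(k)}$, $A=H_{2k}+\lambda_2^kH_0$ and $B=\gamma_kH_k$. Then $A^2\geq2\lambda_2^kd_{2k}$ and $A\cdot B=2\gamma_k\lambda_2^kd_k$, so $A-B$ is big. It therefore has nonnegative degree on the strict transform of $C_{-n}$ for all large $n$. As $H_i\cdot C_{-n}=D_na_{n-i}$, this says
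\[
a_{n-2k}+\lambda_2^ka_n\geq\gamma_ka_{n-k}.
\]
For large $k$ we have $c\theta^k\lambda_2^k\leq\gamma_k/2$, so \eqref{decay} gives $a_{n-k}\leq2\gamma_k^{-1}a_{n-2k}$. Hence $\limsup a_n^{1/n}\leq\lambda_1^{-1}$. The curves are distinct, so $\deg g_n\leq\lambda_2$ for all large $n$. Thus $\delta_n=a_nD_n=\mathrm{e}^{o(n)}$.

By Lemma \ref{weight}, fix $L$ and $m$ such that for infinitely many $m'$ the $L$-good places have weight at least $h(t_{m'})/2$. Take $n=\lfloor\varepsilon m'\rfloor$ for a small $\varepsilon>0$. B\'ezout's theorem gives $|\cZ|\leq\delta_n\delta_{n+r^\flat}=\mathrm{e}^{o(m')}$.

By Zariski's main theorem, $f$ identifies $\{J\neq0\}$ with an open subset of a finite cover of $\mathbb{P}^N$. Consequently there is $c_1>1$ such that
\begin{equation}\label{back}
1+h(z)\leq c_1(1+h(f(z)))\qquad\text{whenever }J(z)\neq0.
\end{equation}
So the points of $\cZ$ have height at most $c_1^nh_m$. Also $x_{m'-n}\notin\cZ$. Lemma \ref{share} and Liouville's inequality now give
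\[
h_{m'}\leq c|\cZ|(h_{m'-n}+c_1^nh_m)\leq\mathrm{e}^{o(m')}(\theta^n+c_1^n\theta^{m'})h_{m'}.
\]
If $c_1^\varepsilon\theta<1$, this is false for large $m'$.
\end{proof}

For a family $\phi=(\phi_v)_v$ of functions on the normalization of $C_{-n}$, define
\[
\langle\phi\rangle_n=\sum_vn_v\int\frac1{D_n}\sum_{G_n(s)=t}\phi_v(s)\,d\mu_v(t).
\]
Here $\mu_v$ is the Haar probability measure on the unit circle if $v$ is archimedean, and the Dirac mass at the Gauss point otherwise. Let $Q$ be a nonzero regular function over $K$ on the normalization. Jensen's formula and the product formula, applied to the norm of $Q$ along $G_n$, give
\begin{equation}\label{mahler}
\langle\log|Q|\rangle_n=\frac1{D_n}\sum_{Q(s)=0}h(G_n(s))\geq0.
\end{equation}
Put $\eta_n=\langle\log^+\|P_n\|\rangle_n$. Part (i) below plays the role of the coefficient bound in \cite[Proposition 3.3]{YZb}.

\begin{lemma}\label{eta}
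There is a constant $c$ such that the following hold.
\begin{enumerate}
\item We have $\eta_n\leq c$ for all $n$.
\item If $g_n'(s)=0$, then $h(G_n(s))\leq cD_n$.
\item If $m<m^*$ are in $S$, then $h(t_{m^*})\leq cD_{m^*-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{large} there is $k$ with $H_k^2=\lambda_2^kH_0^2>4d_k$. So $H_k-2H_0$ is big, and a multiple $l(H_k-2H_0)$ has a nonzero section over $K$. In the standard trivializations over $\A^N$, this section is a function $\Psi$ which is regular on the part of the model lying over $Y$. Its norm for the standard metrics is bounded at each place. That is,
\[
\log|\Psi(z)|_v+2l\log^+\|z\|_v\leq l\log^+\|f^k(z)\|_v+\log c_v.
\]
For large $n$, the map $P_n$ lifts to the model and $\Psi\circ P_n\neq0$. Averaging and using \eqref{mahler}, we get $\eta_n\leq\eta_{n-k}/2+c$. This proves (i).

By (i) and \eqref{mahler}, for each polynomial $\Phi$ over $K$ there is $c$ such that the zeros $s$ of $\Phi\circ P_n$ satisfy $h(G_n(s))\leq cD_n$ whenever $\Phi\circ P_n\neq0$. If $f$ is \'etale at $P_n(s)$, then it induces an isomorphism of the normalized branches, so $g_n'(s)\neq0$. Taking $\Phi=J$ proves (ii) in the $\A^1$-case, and (ii) is trivial in the $\Gm$-case. For (iii), note that $x_m\in C\cap C_{-(m^*-m)}$, and take for $\Phi$ one of the fixed equations of $C$ which does not vanish on $C_{-(m^*-m)}$.
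\end{proof}

Rescaling the coordinates on the normalizations over $\Qb$, except on $\widetilde C$, makes every $g_n$ monic. We call these the \emph{monic coordinates}.

\begin{proposition}\label{branch}
The set $\mathcal{B}\subseteq\A^1$ of all critical values of all the $G_n$ is finite.
\end{proposition}

\begin{proof}
We may assume that we are in the $\A^1$-case. The sets of critical values increase with $n$, so it suffices to bound their cardinalities. Fix $n$ with $D_n\geq2$.

\emph{Step 1: a whole fiber is shared.} Choose $L$ and $\varepsilon$ with $(1-1/L)(1-\varepsilon)>1-1/D_n$. Let $m\geq n$ be one of the infinitely many elements provided by Lemma \ref{weight}, such that $t_m$ is not a critical value of $G_n$. As $m'$ runs through the corresponding infinite set, $\cZ$ is a subset of the finite set $P_n(G_n^{-1}(t_m))$. We may assume that it is constant.

The points of $\cZ$ are smooth on $C_{-n}$, because $f^n$ is \'etale there. So the ideal of $\cZ$ pulls back under $P_n$ to the ideal generated by a polynomial $Q\in K[t]$ of degree $|\cZ|$. Write $x_{m'-n}=P_n(s)$. Lemma \ref{share} gives $0<|Q(s)|_v\leq c_v|q|_v^{1-1/L}$ at every $L$-good place. Hence
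\[
(1-1/L)(1-\varepsilon)h(t_{m'})\leq h(Q(s))+O(1)\leq\frac{|\cZ|}{D_n}h(t_{m'})+O(1).
\]
So $|\cZ|=D_n$. We fix one such $m'$.

\emph{Step 2: the splitting field is small.} Put $g=g_{r^\flat+1}\circ\dots\circ g_{r^\flat+n}$, and let $s^\flat\in K$ be the parameter of the smooth point $x_m$ of $C_{-r^\flat}$. Each point of $\cZ$ is the image under $P_{r^\flat+n}$ of a root of $g-s^\flat$. So $\deg g\geq2$, and the splitting field $K_m=K(\cZ)$ of $G_n-t_m$ is contained in the splitting field of $g-s^\flat$.

The parameter $s_0\in K$ of $x_{m-n}$ on $C_{-r^\flat-n}$ is a simple root of $g-s^\flat$. The innermost nonlinear factor of $g$ provides a second root $s_1\neq s_0$, with $[K(s_1):K]\leq d^N$.

Let $B$ consist of $t_{m^\flat}$ and the critical values of $G_{r^\flat+n}$. Every root of $g-s^\flat$ lies in $G_{r^\flat+n}^{-1}(B)$. The degree $D_k$ at least doubles whenever $g_k$ has a critical point. So Lemma \ref{eta}(ii),(iii) gives $\sum_{\beta\in B}h(\beta)\leq cD_{r^\flat+n}$. Apply Lemma \ref{diam} at all places. It shows that, in the monic coordinates, the differences of the roots of $g-s^\flat$ have height bounded independently of $m$.

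The ratios $(s-s_0)/(s_1-s_0)$, where $s$ runs over the roots, do not depend on the coordinate. They have bounded height and degree at most $(d^{Nn})!$ over $K$. By Northcott's theorem they lie in a number field $K'\supseteq K$ which is independent of $m$. Thus $K_m\subseteq K'(s_1)$, and
\[
[K'K_m:K']\leq d^N\qquad\text{for infinitely many }m\in S.
\]

\emph{Step 3: the monodromy is small.} Let $Z\to\A^1$ be the Galois closure of $G_n$ over $\Qb$, with group $\Gamma$. Enlarge $K'$ so that $Z$, its maps to the source of $G_n$ and the action of $\Gamma$ are defined over it. For each $m$ as above, a point of $Z$ over $t_m$ has a decomposition group $\Gamma_0$ of order at most $d^N$, and its image in $Z/\Gamma_0$ is $K'$-rational and integral. Some $\Gamma_0$ occurs infinitely often. By Siegel's theorem, $Z/\Gamma_0$ has at most two points at infinity.

The inertia at infinity is generated by a $D_n$-cycle, so $Z$ has $|\Gamma|/D_n$ points at infinity. Therefore the stabilizers of the transitive action of $\Gamma$ on the $D_n$ sheets have order $|\Gamma|/D_n\leq2d^N$.

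Let $\sigma\neq1$ in $\Gamma$ move a proportion $\phi$ of the sheets and have $k$ conjugates. The supports of the conjugates cover all sheets, so $k\phi\geq1$. Each stabilizer contains $k(1-\phi)$ conjugates, so $k(1-\phi)\leq2d^N$. Hence $\phi\geq1/(2d^N+1)$. Each critical value thus accounts for at least $D_n/(4d^N+2)$ zeros of $G_n'$, counted with multiplicity. So $G_n$ has at most $4d^N+2$ critical values.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}]
Enlarge $T$ so that at each $v\notin T$ the set $\mathcal{B}$ is integral, the constant in Lemma \ref{diam} equals $1$, and the residue characteristic $p$ exceeds $d^N$. By Lemma \ref{weight}, some pair $(m,m')$ has a good place $v$.

We work at $v$ in the monic coordinates. By Lemma \ref{diam}, the preimage under $G_n$ of the closed unit disc has diameter at most $1$. So, after a translation of the source, $G_n$ is monic with integral coefficients; no translation is needed in the $\Gm$-case. The Gauss point is then its own only preimage. All local terms of $\eta_n$ are nonnegative, so Lemma \ref{eta}(i) bounds the Gauss norm of $P_n$. Hence $\|P_n\|_v$ is bounded independently of $n$ on the preimage of $\{|t|_v\leq1\}$ in the $\A^1$-case, and on the preimage of $\{|t|_v=1\}$ in the $\Gm$-case.

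Apply Lemma \ref{normal} with $a=x_{m^\flat}$. Let $\tau$ be an accumulation point of the $t_{m''}$ with $m''\in S$ and $m''\equiv m^\flat\pmod r$. Then $P(\tau)\in W$. For each $k$, the germ $U^{-k}\circ\Lambda_\varpi^{-k}\circ P$ is defined at $\tau$, with values in $\Omega$. It passes through infinitely many of the points $x_{m''-kr}$, so it lies in $C_{-kr}$. Hence it equals $P_{kr}\circ\iota_k$ for an analytic germ $\iota_k$ with $G_{kr}\circ\iota_k=\mathrm{id}$.

Let $\mathbb{B}$ be a closed disc about $\tau$, of radius less than $1$, which does not meet $\mathcal{B}\setminus\{\tau\}$. The component of $G_{kr}^{-1}(\mathbb{B})$ containing $\iota_k(\tau)$ is a disc. Its degree $e$ over $\mathbb{B}$ is a product of integers at most $d^N$, so it is prime to $p$. This disc therefore contains $e-1$ critical points, counted with multiplicity. They all lie over $\tau$, so $\tau$ has a single preimage in the disc, of multiplicity $e$. But $\iota_k(\tau)$ is a simple preimage. Thus $e=1$, and $\iota_k$ extends to $\mathbb{B}$.

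The maps $P_{kr}\circ\iota_k$ are uniformly bounded on $\mathbb{B}$ and send $\tau$ into $\Omega$. By the Schwarz lemma and Lemma \ref{normal}(i), they all send one smaller disc $\mathbb{B}'$ about $\tau$ into $\Omega$. Since $F^k\circ P_{kr}\circ\iota_k=P$, we obtain
\[
P(\mathbb{B}')\subseteq\bigcap_kF^k(\Omega)=W.
\]
So $\cX$ vanishes at the infinitely many points of $\mathcal{O}_F(a)$ in $P(\mathbb{B}')$. This contradicts Lemma \ref{leaf}.
\end{proof}

\subsection{Proofs of Theorem \ref{mainthm} and Corollary \ref{cor}}\label{sec3.3}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We may assume that $f$ is unramified at every $x_j=f^j(x)$. Let $\Psi=(\Psi_1,\dots,\Psi_k)$ generate the ideal of $X$ in $\A^N$, and let $f_0$ be a polynomial extension of $f$ to $\A^N$. Let $K$ be a number field over which $\Psi$, $f_0$ and $x$ are defined. For every constant $N\times k$ matrix $M$, the map $f_M=f_0+M\Psi$ also extends $f$.

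The map $Df_0(x_j)$ is injective on $\ker D\Psi(x_j)$, the tangent space of $X$. So $\det Df_M(x_j)$ is a nonzero polynomial over $K$, of degree at most $N$, in the entries of $M$. Take the entries to be $\xi^{(N+1)^i}$ for $0\leq i<Nk$, where $\xi\in\Qb$ has sufficiently large degree over $K$. Then no such polynomial vanishes at $M$.

If $C$ were not periodic, $(f_M,x,C)$ would be a counterexample. This contradicts Propositions \ref{propA} and \ref{propB}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In case (i) we have $h(x_n)\asymp d^n$, so Theorem \ref{mainthm} applies.

In case (ii), let $H_k$ be the pull-back of the hyperplane class by $f^k$ on a suitable model of $\mathbb{P}^N$. Siu's inequality shows that $H_k-3H_0$ is big for some $k$. So $h(f^k(z))\geq3h(z)-O(1)$ outside a proper closed subset $Z$, and $h_{j+k}\geq2h_j$ for all large $j$ with $x_j\notin Z$. By \eqref{back}, $h_{j+1}\geq h_j/c_1$ for all large $j$. A Zariski dense orbit meets $Z$ at a set of times of Banach density zero \cite{BGT15}. Hence there is $\theta<1$ with $h_{j-n}\leq c\theta^nh_j$ for all $n\leq j$, and the orbit has geometric height growth.

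In case (iii), $\det Df=\pm\partial Q/\partial z_1$ has no zero on the orbit. Write $x_n=(u_n,\dots,u_{n+N-1})$. There are $a,b\in\{1,\dots,N\}$ such that $u_n\geq u_{n-N}$ and $u_n\geq u_{n-a}u_{n-b}$ for all $n\geq N$. So $h(x_n)$ is nondecreasing, and $h(x_{n+a+b})\geq2h(x_n)$ for $n\geq N$. Again the orbit has geometric height growth.
\end{proof}

\end{document}
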